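# Dynamic and local perfect sampling in constant time, up to the uniqueness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an exact sample from a bounded-degree permissive graphical model can be maintained in constant expected time per update whenever the model is coupling independent. For classes closed under pinning, this condition is also necessary. It covers proper colourings with $q\ge(11/6-\varepsilon_0)\Delta$ colours. For the hardcore and Ising models we cover the entire tree uniqueness regime on all graphs, with update time independent of the maximum degree. At the threshold itself, constant update time is impossible. The main tool is an exact sampler for a single spin that runs in constant expected time. It also yields linear-time perfect sampling, and subquadratic approximate counting for the hardcore model throughout the uniqueness regime.

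## 1. Introduction

A graphical model has a set $V$ of $n$ variables with values in $[q]$ and a set $E\subseteq 2^V$ of constraints. Each variable has a probability vector $\phi_v$, and each constraint has a function $\phi_e:[q]^e\to[0,1]$. The Gibbs distribution is
$$\mu(x)\propto\prod_{v\in V}\phi_v(x_v)\prod_{e\in E}\phi_e(x_e).$$
Two variables are *adjacent* if they share a constraint. Degrees and distances refer to this graph, and $\Delta\ge2$ bounds its degree.

An *update of size $k$* adds, deletes or changes factors that involve only variables in a set $U$ of size $k$. Feng, Vishnoi and Yin [FVY] introduced the following *dynamic sampling* problem. Given an exact sample from the old model and an update chosen independently of that sample, modify the sample into an exact sample from the new model.

### 1.1 Previous results

Let $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$ be the hardcore uniqueness threshold. The table lists the known regimes on general graphs of maximum degree $\Delta$. A *local* sampler draws one spin from its marginal in expected time independent of $n$.

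| | Hardcore | Ising: lower bound on $e^{-2\lvert\beta\rvert}$ | Colourings |
|---|---|---|---|
| Exact dynamic [FVY] | $\lambda\le\frac1{\sqrt2\Delta-1}$ | $1-\frac1{2.222\Delta+1}$ | none |
| Approximate dynamic [FHSY] | $\lambda<\frac2{\Delta-2}$ | $1-\frac2{\Delta+1}$ | $q>2\Delta$ |
| Exact local [AJ, LWY] | $\lambda<\frac1{\Delta-1}$ | $1-\frac1{2\Delta}$ | $q\ge65\Delta$ |
| **Here: exact dynamic and local** | $\lambda<\lambda_c(\Delta)$ | $1-\frac2\Delta$ | $q\ge(\frac{11}6-\varepsilon_0)\Delta$ |

For general models, [FVY] require $\phi_e^2\ge 1-(1-\delta)/(D+1)$, where $D$ is the degree of the dependency graph of the constraints. A version of [LWY] also gives a dynamic sampler in its soft-constraint regime. The algorithm of [FHSY] stores a whole Markov chain trajectory.

The exact samplers of [FGY] and [AJ] work when strong spatial mixing is faster than neighbourhood growth. This reaches the uniqueness threshold on graphs of subexponential growth, but not on general graphs. For static near-linear-time perfect sampling of colourings, the best bound we know is $q\ge(2.5+o(1))\Delta$ [DLYZ].

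Among the open problems of [FVY] are dynamic sampling of colourings, and reaching the uniqueness threshold, including on graphs of unbounded degree. Chen, Chen, Liu and Zhang [CCLZ] ask for subquadratic counting in the whole hardcore uniqueness regime, and reduce this to exact local sampling. We solve these problems.

### 1.2 New results

A model is *$\gamma$-permissive*, for $\gamma>0$, if for every $v$ and every assignment to the other variables,
$$\sum_{x_v}\phi_v(x_v)\prod_{e\ni v}\phi_e(x_e)\ge\gamma. \tag{1}$$
This allows hard constraints and arbitrarily small marginals.

A *pinning* is any $\tau\in[q]^\Lambda$ with $\Lambda\subseteq V$, feasible or not. Variables outside $\Lambda$ are *free*. Give each extension $x$ of $\tau$ the weight $\prod_{v\notin\Lambda}\phi_v(x_v)\prod_{e\not\subseteq\Lambda}\phi_e(x_e)$. Let $Z^\tau$ be the total weight, $\mu^\tau$ the normalised distribution, and $\mu^\tau_U$ its marginal on $U$. If $k$ variables are free, then
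$$\gamma^k\le Z^\tau\le1. \tag{2}$$
To see this, order the free variables, assign each constraint to its last free variable, and sum the variables out in reverse order. Each sum lies in $[\gamma,1]$, because dropping constraints only increases the left side of (1).

The model is *$C$-coupling independent* [CZ, CFGZZ] if, whenever $\tau,\tau'\in[q]^\Lambda$ differ at one variable, $\mu^\tau$ and $\mu^{\tau'}$ have a coupling with expected Hamming distance at most $C$.

**Theorem 1.** Fix $q,\Delta,\gamma,C$. Let $\mathcal I$ be a $\gamma$-permissive, $C$-coupling independent model of degree at most $\Delta$.

**(a)** For every pinning $\tau$ and every $U\subseteq V$, an exact sample from $\mu^\tau_U$ can be drawn in expected time $O(|U|)$. In particular, $\mu$ can be sampled exactly in expected time $O(n)$.

**(b)** Suppose $\mathcal I$ arises from any model by an update of size $k$. Then an exact sample from the old model can be turned into an exact sample from $\mathcal I$ in expected time $O(k)$.

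The hypothesis of coupling independence cannot be weakened. Consider a class of $\gamma$-permissive models of degree at most $\Delta$ that is closed under substituting pinned values into the constraints. Changing one pinned value is an update of size at most $\Delta$ within the class. The input and output of a dynamic sampler form a coupling whose Hamming distance is at most the running time. Hence **such a class has an exact dynamic sampler with expected time $O(k)$ if and only if it is uniformly coupling independent.**

**Theorem 2.** For every $\delta\in(0,1)$ there is a constant $K_\delta$ such that the following holds for all $\Delta\ge3$. On graphs of maximum degree at most $\Delta$, consider either of these classes:

- hardcore models with fugacities $0\le\lambda_v\le(1-\delta)\lambda_c(\Delta)$;
- Ising models with $(\Delta-1)\tanh|\beta_e|\le1-\delta$ and arbitrary external fields.

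Then $\mu_U$ can be sampled exactly in expected time $K_\delta|U|$. An update of size $k$ within the class can be processed exactly in expected time $K_\delta k$.

For $\delta=0$ and every fixed $\Delta\ge3$, both classes contain updates of size one that require expected time $\Omega(\log n)$.

**Corollary 3.** Fix $\Delta\ge3$ and the model parameters.

1. Both conclusions of Theorem 1 hold for uniform proper $q$-colourings in each of these cases:
   - $q\ge(11/6-\varepsilon_0)\Delta$, where $\varepsilon_0\approx10^{-5}$;
   - $q\ge1.809\Delta$ and $\Delta\ge125$;
   - $q\ge\Delta+3$ and the girth exceeds a sufficiently large constant.
2. They hold for matchings with any fixed edge activity.
3. For $\lambda<\lambda_c(\Delta)$, the hardcore partition function has an FPRAS with expected time $\widetilde O(n^{2-c}\varepsilon^{-2})$, for some $c=c(\Delta,\lambda)>0$.

**Model of computation.** We use a real RAM with uniform random reals and unit-cost arithmetic, $\exp$, $\log$ and floor. The graph is stored in adjacency arrays, with a hash table giving the positions of each edge. The sample is an array modified in place. Temporary pins are kept in a hash table. Only the model and the sample persist between updates.

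**Limitations.** The constants are large. The algorithms are sequential, whereas that of [FVY] is also parallel. We do not obtain the polynomial dependence on $\Delta$ for matchings that [FVY] ask for. Static approximate sampling of colourings is known with fewer colours than in Corollary 3 [Y].

**Method.** Correlation decay approximates every conditional marginal to any fixed accuracy in constant time. The *errors* of these approximations satisfy an exact polynomial system whose linear part is a contraction. After rescaling, the constant and nonlinear parts are as small as we wish. A subcritical branching process then gives a bounded unbiased estimator of the error. Neighbourhood growth affects the cost of each node of this process, but not its subcriticality.

## 2. A branching estimator

The following lemma is a form of the classical Monte Carlo solution of fixed-point equations, going back to von Neumann and Ulam for linear equations and to McKean for nonlinear ones.

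**Lemma 4.** Let $\mathcal J$ be finite, $x\in[-1,1]^{\mathcal J}$ and $\vartheta<1$. Suppose that for each $j\in\mathcal J$ a random experiment $\mathrm{Expand}(j)$ returns a weight $W\in[-1,1]$ and a possibly empty list $j_1,\dots,j_k\in\mathcal J$, with
$$\mathbb E k\le\vartheta,\qquad x_j=\mathbb E[Wx_{j_1}\cdots x_{j_k}].$$
Let $\mathrm{Est}(j)$ run $\mathrm{Expand}(j)$ and return $W\prod_i\mathrm{Est}(j_i)$, using independent recursive calls. Then the expected number of calls in generation $g$ is at most $\vartheta^g$. The output lies in $[-1,1]$ and has mean $x_j$.

*Proof.* The bound on generations follows by induction. So the recursion terminates almost surely, with output in $[-1,1]$. The vector $m$ of means satisfies the same equations as $x$. Since
$$\Big|\prod_i m_{j_i}-\prod_i x_{j_i}\Big|\le k\|m-x\|_\infty,$$
we get $\|m-x\|_\infty\le\vartheta\|m-x\|_\infty$. Hence $m=x$. ∎

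## 3. Proof of Theorem 1

In this section constants depend on $q,\Delta,\gamma,C$.

### 3.1 Decay of influence

The first lemma is due to [CFGZZ] for pairwise interactions. We repeat the argument in our setting. Put $L=\lceil2C\rceil$ and $\alpha_R=C\,2^{-\lfloor(R-1)/L\rfloor}$.

**Lemma 5.** Let $\tau,\tau'$ differ only at $v$, and let $R\ge1$. Some coupling of $\mu^\tau$ and $\mu^{\tau'}$ has at most $\alpha_R$ expected disagreements at distance at least $R$ from $v$.

*Proof.* Let $\alpha_R^*\le C$ be the best bound valid for all such pairs. It suffices to show $\alpha^*_{R+L}\le\alpha^*_R/2$.

Take a coupling with at most $C$ expected disagreements. For some $r\in\{1,\dots,L\}$, it has at most $1/2$ expected disagreements at distance exactly $r$ from $v$. Keep this coupling on the ball of radius $r$.

Given the values in the ball, the laws outside do not depend on the values at distance less than $r$. Interpolate between the two laws by changing the disagreeing sphere values one at a time. A variable at distance at least $R+L$ from $v$ is at distance at least $R$ from the sphere. So each change costs at most $\alpha_R^*$ expected disagreements among such variables. Composing the couplings gives the claim. ∎

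We need to reverse the direction of influence and make the bound multiplicative. For $R\ge3$ put
$$D_R=\gamma^{-2\Delta-1}(\Delta^2+1)\alpha_{R-2},\qquad h_R=D_R(1+R\ln\Delta).$$
Then $h_R\to0$. The harmonic-sum argument in part (b) below comes from [CLMM].

**Lemma 6.** Let $v$ be free under $\tau$, let $a\in[q]$, and let $S$ be the set of free variables at distance exactly $R\ge3$ from $v$.

**(a)** $\displaystyle\sum_{u\in S}\max_{c\in[q]}\big|\mu_v^{\tau,u=c}(a)-\mu_v^\tau(a)\big|\le D_R\,\mu_v^\tau(a)$.

**(b)** If $h_R<1$, then every assignment $\sigma$ to a subset of $S$ satisfies
$$(1-h_R)\mu_v^\tau(a)\le\mu_v^{\tau\cup\sigma}(a)\le(1-h_R)^{-1}\mu_v^\tau(a).$$

*Proof.* (a) For each $u\in S$ fix a maximising $c$. Let $A$ consist of $u$ and its free neighbours. For an assignment $y$ to $V\setminus A$ extending $\tau$, the marginal weights of $y$ under $\mu^\tau$ and $\mu^{\tau,u=c}$ are $w(y)Z^y$ and $w(y)Z^{y,u=c}$. Here $w(y)$ is the product of the factors that avoid $A$ and contain a free variable.

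So the second marginal has density $f_u(y)\propto Z^{y,u=c}/Z^y$ with respect to the first. By (2), this ratio lies in $[\gamma^\Delta,\gamma^{-\Delta-1}]$. Since $f_u$ has mean one, $0\le f_u\le\gamma^{-2\Delta-1}$. Moreover, $f_u$ depends only on variables within distance two of $u$.

As $v\notin A$,
$$\mu_v^{\tau,u=c}(a)-\mu_v^\tau(a)=\mu_v^\tau(a)\sum_{a'}\mu_v^\tau(a')\Big(\mathbb E_{\mu^{\tau,v=a}}f_u-\mathbb E_{\mu^{\tau,v=a'}}f_u\Big).$$
For each $a'$, use the coupling of Lemma 5 with radius $R-2$. The two values of $f_u$ agree unless there is a disagreement within distance two of $u$. Each disagreement is that close to at most $\Delta^2+1$ variables $u$. Summing over $u$ proves (a).

(b) Pin the variables of $\sigma$ one at a time. When $\ell$ of them remain, part (a) for the current pinning supplies one that changes the marginal by a factor in $[1-D_R/\ell,\,1+D_R/\ell]$. Since $|S|\le\Delta^R$, we have $\sum_\ell D_R/\ell\le h_R$. The product of the factors therefore lies between $1-h_R$ and $e^{h_R}\le(1-h_R)^{-1}$. ∎

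### 3.2 The local sampler

Choose constants in this order:
$$R\ge3\text{ with }h_R\le\tfrac1{20},\qquad N=\Delta^R,\qquad\varepsilon=\tfrac1{20N},\qquad\eta=\tfrac\varepsilon{10},\qquad R'\ge3\text{ with }h_{R'}\le\tfrac\eta2.$$

Write $p(\tau,v,a)=\mu_v^\tau(a)$ for $v$ free. Let $\hat p(\tau,v,a)$ be the same marginal after all free variables at distance $R'$ from $v$ are also pinned to $1$. It can be computed by enumeration in constant time.

By Lemma 6(b), $p$ and $\hat p$ have the same support. Let $\mathcal J$ be this set of triples. The same lemma allows us to write
$$p(j)=\hat p(j)(1+\varepsilon x_j),\qquad|x_j|\le\eta/\varepsilon=\tfrac1{10}\qquad(j\in\mathcal J). \tag{3}$$

**Lemma 7.** For each $j\in\mathcal J$ one can compute in constant time a polynomial $F_j$ of degree at most two with $x_j=F_j(x)$. The absolute values of its constant, linear and quadratic coefficients sum to at most $1/5$, $1/5$ and $1/10$, respectively.

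*Proof.* Let $j=(\tau,v,a)$. Let $S$ be the set of free variables at distance $R$ from $v$, and let $m=|S|\le N$. Define a random sequence of pinnings starting from $\tau_0=\tau$. At step $i=1,\dots,m$:

- Let $u_i$ be the first still-free variable $u\in S$ minimising
$$\max_c\big|\hat p(\tau_{i-1}\cup\{u=c\},v,a)-\hat p(\tau_{i-1},v,a)\big|.$$
- Draw $c_i\sim\hat p(\tau_{i-1},u_i,\cdot)$ and set $\tau_i=\tau_{i-1}\cup\{u_i=c_i\}$.

There are at most $q^N$ outcomes, and their probabilities are computable in constant time. Put
$$j_i=(\tau_{i-1},u_i,c_i),\qquad k_i=(\tau_i,v,a),\qquad M_i=p(k_i),\qquad\hat M_i=\hat p(k_i).$$
By Lemma 6(b) and (3), both $p(\tau\cup\sigma,v,a)$ and $\hat p(\tau\cup\sigma,v,a)$ lie in $(0,2\hat M_0]$ for every partial assignment $\sigma$ to $S$. In particular $k_i\in\mathcal J$. Also $j_i\in\mathcal J$ by construction.

Let $\mathbb E_{i-1}$ denote expectation given the first $i-1$ steps. The law of total probability gives
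$$M_{i-1}=\mathbb E_{i-1}\big[(1+\varepsilon x_{j_i})M_i\big].$$
Both $p(\tau_{i-1},u_i,\cdot)$ and $\hat p(\tau_{i-1},u_i,\cdot)$ sum to one, so $\mathbb E_{i-1}x_{j_i}=0$. Using $M_i=\hat M_i(1+\varepsilon x_{k_i})$, we get
$$M_{i-1}-\mathbb E_{i-1}M_i=\mathbb E_{i-1}\big[\varepsilon(\hat M_i-\hat M_{i-1})x_{j_i}+\varepsilon^2\hat M_ix_{j_i}x_{k_i}\big].$$
Take expectations, sum over $i$, and substitute $M_0=\hat M_0(1+\varepsilon x_j)$:
$$x_j=\frac{\mathbb EM_m-\hat M_0}{\varepsilon\hat M_0}+\mathbb E\sum_{i=1}^m\frac{\hat M_i-\hat M_{i-1}}{\hat M_0}\,x_{j_i}+\varepsilon\,\mathbb E\sum_{i=1}^m\frac{\hat M_i}{\hat M_0}\,x_{j_i}x_{k_i}. \tag{4}$$
The pinning $\tau_m$ covers the whole sphere, so $M_m$ is computable by enumeration. Thus the right side of (4) is an explicit polynomial $F_j$.

It remains to bound the coefficients. The quadratic ones sum to at most $2N\varepsilon=1/10$.

Suppose $\ell$ variables of $S$ are free before step $i$. By Lemma 6(a), one of them changes the true marginal by at most $D_RM_{i-1}/\ell$, whatever value it receives. Each of the two approximations being compared has error at most $2\eta\hat M_0$. By the choice of $u_i$,
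$$|\hat M_i-\hat M_{i-1}|\le(2D_R/\ell+4\eta)\hat M_0.$$
So the linear coefficients have absolute sum at most $2h_R+4N\eta\le1/5$.

Finally, (3) and (4) bound the absolute value of the constant term by $\frac1{10}+\frac1{50}+\frac1{1000}<\frac15$. ∎

*Proof of Theorem 1(a).* Let $\mathrm{Expand}(j)$ select each monomial of $F_j$ with probability equal to the absolute value of its coefficient. It returns the sign of that coefficient and the indices in the monomial. With the remaining probability it returns weight zero and the empty list.

Lemma 4 applies with $\vartheta=2/5$. Each recursive call adds at most $N$ pins, which are removed on return. So $\mathrm{Est}(j)$ takes constant expected time.

To sample from $\mu_v^\tau$, propose $a\sim\hat p(\tau,v,\cdot)$ and accept with probability
$$\tfrac12\big(1+\varepsilon\,\mathrm{Est}(\tau,v,a)\big).$$
Repeat until acceptance. A round outputs $a$ with probability exactly $p(\tau,v,a)/2$. Hence the output is exact, and the expected number of rounds is two.

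To sample from $\mu_U^\tau$, sample and pin the free variables of $U$ one at a time. ∎

### 3.3 Changing one pin

**Lemma 8.** Let $\tau,\tau'$ differ only at $v$. A sample $X\sim\mu^\tau$ can be turned into a sample from $\mu^{\tau'}$ in constant expected time.

*Proof.* Fix $r\ge1$ with $\alpha_r\le1/4$, and put $b=\Delta^{r+1}$ and $t=16b^2q^b$. Let $B$ be the set of free variables within distance $r$ of $v$, so that $|B|\le b$. Let $S\subseteq B$ consist of those at distance exactly $r$.

Write $P=\mu_B^\tau$ and $P'=\mu_B^{\tau'}$. The *cost* of a coupling on $[q]^B$ is its expected number of disagreements in $S$. By Lemma 5, $P$ and $P'$ have a coupling of cost at most $1/4$. We cannot compute this coupling. Instead we hide $X_B$ in a batch of fresh samples and couple the batches, as in minibatch optimal transport.

1. Set $\xi_1=X_B$. Using Theorem 1(a), draw independent $\xi_2,\dots,\xi_t\sim P$ and $\xi'_1,\dots,\xi'_t\sim P'$. Let $Q$ and $Q'$ be the two empirical distributions.
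2. Compute a minimum-cost coupling $\pi$ of $Q$ and $Q'$, as a function of $(Q,Q')$ only. Draw $Y$ from $\pi(\xi_1,\cdot)/Q(\xi_1)$.
3. Pin $B$. Overwrite $X_v$ by $\tau'_v$ and $X_{B\setminus S}$ by $Y_{B\setminus S}$.
4. For each $u\in S$ with $X_u\ne Y_u$ in turn, recursively change the pin at $u$ to $Y_u$. Then unpin $B$.

The $\xi_i$ are i.i.d., so $\xi_1$ has law $Q$ given $(Q,Q')$. Hence $(\xi_1,Y)$ has conditional law $\pi$, and $Y$ has law $\mathbb EQ'=P'$ exactly.

By Cauchy–Schwarz, $\mathbb E\,d_{\rm TV}(Q,P)\le\frac12\sqrt{q^b/t}=1/(8b)$, and likewise for $Q'$. By the triangle inequality for transport costs, the expected number of recursive calls in step 4 is at most
$$\frac14+2b\cdot\frac1{8b}=\frac12. \tag{5}$$

We now induct on the number of free variables, which is strictly smaller in every recursive call. Condition on $(\xi_1,Y)$. Since $Y$ depends on $X$ only through $\xi_1$, the configuration $X$ has law $\mu^{\tau\cup\xi_1}$. The values overwritten in step 3 share no constraint with a free variable outside $B$. So after step 3, $X$ has the Gibbs law of the current pinning.

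By induction, each call in step 4 preserves this property. The final conditional law is therefore $\mu^{\tau'\cup Y}$. Since $Y\sim P'$, the output has law $\mu^{\tau'}$.

Let the constant $T_0$ bound the expected time spent outside recursive calls. Given $(\xi_1,Y)$, each recursive call has a correctly distributed input, so by induction it takes expected time at most $2T_0$. By (5), the total is at most $T_0+\frac12\cdot2T_0=2T_0$. ∎

*Proof of Theorem 1(b).* Let $U$ be the set of variables involved in the update, and let $\mu$ be the new distribution. All changed factors lie inside $U$. So, given $X_U$, the old sample $X$ has law $\mu^{X_U}$.

Draw $Y\sim\mu_U$ independently, using part (a). Pin $U$ and change its values from $X_U$ to $Y$ one at a time, using Lemma 8. Given $(X_U,Y)$, the result has law $\mu^Y$. Its unconditional law is thus $\mu$. The expected time is $O(|U|)$. ∎

## 4. Proof of Theorem 2

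In this section constants depend **only on $\delta$**. We can no longer compute the approximations by enumeration, so we estimate them too.

Use spins $\{0,1\}$. Spin $1$ at $v$ has activity $\lambda_v$. An edge has weight $A$ if both ends are $1$, weight $B$ if both are $0$, and weight $1$ otherwise. The hardcore model has $(A,B)=(0,1)$. The Ising model has $A=B=e^{2\beta_e}$ on edge $e$. With $d=\Delta-1\ge2$, we have
$$\lambda_c\le8/d\le12/\Delta,\qquad e^{2|\beta_e|}\le\frac{d+1}{d-1}\le1+\frac4d. \tag{6}$$

### 4.1 The tree recursion

We recall Weitz's recursion [W] in a convenient form. In a *state*, each pinned vertex *shows* a spin to each neighbour, and that neighbour interacts with the shown spin. Our pinned vertices always show one spin to an initial segment of their adjacency array and one spin to the rest. Such a pin takes $O(1)$ words.

A *node* $\nu$ is a state together with a free vertex $v$. At a *non-root* node, one specified edge from $v$ to a pinned vertex is ignored. Put $\lambda_\nu=\lambda_v$, with one exception: in the hardcore model, $\lambda_\nu=0$ if $v$ is shown a $1$ along an edge that is not ignored.

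A node has $\Delta$ *slots*, indexed by positions in the adjacency array of $v$. If slot $i$ holds a free vertex $u$, it has a *child* node at $u$, also denoted $i$. In the child, $v$ is pinned, it shows $1$ to earlier neighbours and $0$ to later ones, and the edge $vu$ is ignored.

The odds of spin $1$ at $v$ equal $\lambda_\nu r_\nu$, where
$$r_\nu=\prod_{i=1}^\Delta g_i(r_i),\qquad g_i(r)=\frac{A\lambda_ir+1}{\lambda_ir+B}. \tag{7}$$
For a childless slot, $g_i$ is instead a constant. It is $e^{\pm2\beta_e}$ for a non-ignored Ising edge to a pinned vertex, and $1$ otherwise.

To verify (7), switch the spins shown by $v$ from $0$ to $1$ one at a time and telescope the ratio of partition functions. Switching from $1$ to $0$ gives the same $r_\nu$. So (7) also holds if $0$ and $1$ are exchanged in the definition of the children.

Let $\Omega=[e^{-12},1]$ for the hardcore model and $\Omega=[e^{-12},e^{12}]$ for the Ising model. By (6), $|\ln g_i|\le12/\Delta$ on $\Omega$, and $g_i\le1$ in the hardcore case. So the recursion preserves $\Omega$, and every $r_\nu$ lies in $\Omega$. Define
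$$T_i(r)=\frac{\lambda_ir}{\lambda_ir+B},\qquad a_i(r)=\frac{rg_i'(r)}{g_i(r)}=\frac{A\lambda_ir}{A\lambda_ir+1}-T_i(r), \tag{8}$$
with $a_i=T_i=0$ for childless slots. Direct calculation gives
$$g_i\big(r(1+z)\big)=g_i(r)\Big(1+\frac{a_i(r)z}{1+T_i(r)z}\Big). \tag{9}$$
For the Ising model, $a_i$ is a difference of two logistic values whose arguments differ by $4\beta_e$, so $|a_i|\le\tanh|\beta_e|$. In both models $|a_i|\le12/\Delta$ on $\Omega$.

Put $\sigma=\delta/20$, $\zeta=\sigma^2/8$ and $w_*=\zeta^{-1/2}$. For the Ising model, and for childless slots, let $w\equiv1$. For a hardcore node let
$$w_\nu(r)=\Big(\frac{d\lambda_\nu r}{1+\lambda_\nu r}+\zeta\Big)^{-1/2}.$$
This is a regularised form of the potential in [LLY]. On $\Omega$ we have $1/3\le w_\nu\le w_*$ and $|rw_\nu'/w_\nu|\le1/2$.

**Lemma 9.** At a non-root node, for any $s_i\in\Omega$ and $s=\prod_ig_i(s_i)$,
$$\sum_i|a_i(s_i)|\,w_i(s_i)\le(1-\sigma)\,w_\nu(s).$$

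*Proof.* There are at most $d$ children, so the Ising case is immediate.

In the hardcore case put $p_i=|a_i(s_i)|=1-g_i(s_i)$, $\bar p=\frac1d\sum_ip_i$, $Q=\lambda_\nu s$ and $p=Q/(1+Q)$. By AM–GM, $Q\le(1-\delta)\lambda_c(1-\bar p)^d$. The function $(d^2y-1)(1-y)^d$ attains its maximum on $[0,1]$ at $y=1/d$, where it equals $1/\lambda_c$. Thus $(d^2\bar p-1)Q\le1-\delta$.

By Cauchy–Schwarz and $Q\le4$,
$$\Big(\sum_i\sqrt{pp_i}\Big)^2\le\frac{d^2\bar pQ}{1+Q}\le1-\frac\delta{1+Q}\le1-\frac\delta5.$$
Using $p_i\le8/d$, we conclude that
$$\sum_i\frac{p_iw_i(s_i)}{w_\nu(s)}\le\sum_i\sqrt{p_i/d}\,\big(\sqrt{dp}+\sqrt\zeta\big)\le1-\frac\delta{10}+\sqrt{8\zeta}=1-\sigma.\qquad∎$$

Define truncations by $r_\nu^{(0)}=1$ and $r_\nu^{(L+1)}=\prod_ig_i(r_i^{(L)})$. In the coordinates $\int_1^r ds/(s\,w_\nu(s))$, the recursion has partial derivatives $a_iw_i/w_\nu$. By Lemma 9 it contracts the maximum norm by a factor $1-\sigma$. The initial error in these coordinates is at most $36$. So every non-root node satisfies
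$$\big|\ln r_\nu-\ln r_\nu^{(L)}\big|\le\eta_L:=36\,w_*(1-\sigma)^L. \tag{10}$$

### 4.2 Estimable quantities

A *step* is a machine operation, a move to a parent or child, or a query for the parameters of a node or slot. A quantity depending on the instance is *estimable* if it has an unbiased estimator that is bounded by a constant and uses a constant expected number of steps.

We use Huber's linear Bernoulli factory [H]. Given $c>1$, $\kappa\in(0,1)$ and a coin of unknown bias $p$ with $cp\le1-\kappa$, it produces a coin of bias exactly $cp$. It uses at most $9.5c/\kappa$ flips in expectation, and its expected additional work is bounded in terms of $c$ and $\kappa$.

The next lemma is in the spirit of [NP]. Bernoulli factories were previously used for local sampling in [AGPP, LWY].

**Lemma 10.**

**(a)** Sums and products of two estimable quantities are estimable. So are averages over the slots.

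**(b)** Let $z$ be estimable, with $b_0+\kappa\le z\le b_1-\kappa$ for constants $b_0,b_1$ and $\kappa>0$. Then the estimator may be taken to have values in $\{b_0,b_1\}$.

**(c)** If $z$ is estimable and $z\ge\kappa$ for a constant $\kappa>0$, then $z^{-1}$ and $z^{-1/2}$ are estimable.

**(d)** If $z_1,\dots,z_\Delta$ are estimable, so is $\prod_i(1+z_i/\Delta)$.

*Proof.* Let $K$ bound the given estimators.

(a) Use independent estimates for sums and products, and a uniformly random slot for averages.

(b) Enlarge $K$ beyond $|b_0|$ and $|b_1|$. One estimate yields a coin of bias $(K-z)/(2K)$. The factory turns this into bias $(K-z)/(K-b_0)$, whose complement is $(z-b_0)/(K-b_0)$. A second factory gives bias $(z-b_0)/(b_1-b_0)$. Both applications have constant slack. Output $b_1$ on heads and $b_0$ on tails.

(c) Put $y=1-z/K$ and $\varrho=1-\kappa/(2K)$. By (b), $y/\varrho$ has a $\pm1$-valued estimator. For $s\in\{\frac12,1\}$ we have $z^{-s}=K^{-s}\sum_kc_ky^k$ with $0\le c_k\le1$. Draw $k$ with probability $(1-\varrho)\varrho^k$. Output $K^{-s}c_k/(1-\varrho)$ times the product of $k$ independent estimates of $y/\varrho$.

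(d) Select each slot independently with probability $K/(\Delta+K)$. With geometric jumps this takes constant expected time. Output $(1+K/\Delta)^\Delta$ times the product of independent estimates of $z_i/K$ over the selected slots. This has the required mean and is bounded by $e^K$. ∎

With $t=\lambda_i/(1+\lambda_i)$, we have $T_i(r)=tr/(tr+B(1-t))$ and
$$g_i(r)-1=\frac{(A-1)tr+(1-B)(1-t)}{tr+B(1-t)},\qquad a_i(r)=\frac{(AB-1)t(1-t)r}{(Atr+1-t)(tr+B(1-t))}.$$
By (6), both displayed numerators have coefficients $O(1/\Delta)$. All denominators are bounded away from zero on $\Omega$. Lemma 10 therefore gives:
$$\text{if }r\in\Omega\text{ is estimable, then so are }\Delta(g_i(r)-1),\ \Delta a_i(r),\ T_i(r),\ w_i(r). \tag{11}$$
By induction and Lemma 10(d), $r_\nu^{(L)}$ is estimable for every constant $L$.

### 4.3 The local sampler

Put $K=w_*+13$ and $\varepsilon=\sigma/(96K^5)$. The constant $L$ is chosen below. In this subsection $a_i,T_i,w_i$ are evaluated at $r_i^{(L)}$, and $w_\nu$ at $r_\nu^{(L)}$. For a non-root node define $x_\nu$ and $\rho$ by
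$$r_\nu=r_\nu^{(L)}(1+\varepsilon w_\nu x_\nu),\qquad\rho=r_\nu^{(L+1)}/r_\nu^{(L)}.$$
Set $x_i=0$ for childless slots, and put
$$c=\frac{\rho-1}{\varepsilon w_\nu},\qquad\ell_i=\frac{\rho a_iw_i}{w_\nu},\qquad c_{i,k}=a_i(-T_i)^{k-1}(\varepsilon w_i)^k.$$

By (10), $|\ln\rho|\le2\eta_L$. Lemma 9 and $|rw_\nu'/w_\nu|\le1/2$ then give $\sum_i|\ell_i|\le e^{3\eta_L}(1-\sigma)$. So we can fix $L=L(\delta)$ such that at all non-root nodes
$$\rho\le2,\qquad|x_\nu|\le1,\qquad|c|\le\sigma/16,\qquad\sum_i|\ell_i|\le1-3\sigma/4.$$

Substitute (9) into (7) and expand the geometric series. They converge absolutely because $\varepsilon w_*<1$. This gives
$$x_\nu=c+\sum_i\ell_ix_i+\frac\rho{\varepsilon w_\nu}\sum_{\substack{\mathbf k\in\mathbb Z_{\ge0}^\Delta\\|\mathbf k|\ge2}}\ \prod_{i:k_i>0}c_{i,k_i}x_i^{k_i}, \tag{12}$$
where $|\mathbf k|=\sum_ik_i$.

By Section 4.2, $c$ and $\Delta\ell_i$ are estimable. By Lemma 10(b), the quantities $\Delta a_i$, $T_i$, $w_i$ and $\rho/w_\nu$ have estimators bounded by $K$. Their running times depend on $L$, but **the bound $K$ does not**. This is why $\varepsilon$ could be chosen before $L$.

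The experiment $\mathrm{Expand}(\nu)$ takes one of three branches. "Return zero" means weight zero and the empty list. We also return zero whenever the list would contain a childless slot.

**Constant branch, with probability $\sigma/8$.** Return the empty list, with a $\pm1$-valued estimate of $8c/\sigma\in[-\frac12,\frac12]$ as the weight.

**Linear branch, with probability $1-\sigma/4$.** Put $\pi_i=|\ell_i|+\sigma/(4\Delta)$ and $\pi=\sum_i\pi_i$. Then
$$\sigma/4\le\pi\le1-\sigma/2,\qquad\sigma/4\le\Delta\pi_i\le73w_*.$$
A nonzero $\ell_i$ has the known sign of $AB-1$. So $\Delta\pi_i$, $\pi$ and $\ell_i/\pi_i$ are estimable. Moreover, $|\ell_i/\pi_i|$ is bounded away from $1$. Lemma 10(b) supplies all the coins and estimates that follow.

Flip a coin of bias $\pi/(1-\sigma/4)$, and return zero on tails. On heads, repeatedly propose a uniform slot $i$ and accept it with probability $\Delta\pi_i/(100w_*)$. Return the list $(i)$ for the accepted slot, with a fresh $\pm1$-valued estimate of $\ell_i/\pi_i$ as the weight. Overall, slot $i$ is selected with probability $\pi_i$.

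**Nonlinear branch, with probability $\sigma/8$.** Draw independent $k_1,\dots,k_\Delta$ with
$$\Pr[k_i=0]=\frac\Delta{\Delta+1},\qquad\Pr[k_i=k]=\frac{2^{-k}}{\Delta+1}\quad(k\ge1),$$
locating the nonzero entries by geometric jumps. Then $\mathbb E|\mathbf k|\le2$. If $|\mathbf k|<2$, return zero. Otherwise return the list with $k_i$ copies of each $i$. The weight is an estimate of
$$\frac8\sigma\Big(1+\frac1\Delta\Big)^\Delta\frac\rho{\varepsilon w_\nu}\prod_{i:k_i>0}\Delta2^{k_i}c_{i,k_i}.$$
This is the coefficient in (12) divided by the probability of selecting it. To estimate it, replace each occurrence of $\rho/w_\nu$, $\Delta a_i$, $T_i$ and $w_i$ by an independent estimate bounded by $K$. The result has absolute value at most
$$\frac{24K}{\sigma\varepsilon}(2K^2\varepsilon)^{|\mathbf k|}\le\frac{96K^5\varepsilon}\sigma=1.$$

The three branches reproduce the three parts of (12). They use a constant expected number of steps, and the expected list length is at most $\pi+2\cdot\sigma/8\le1-\sigma/4$. So Lemma 4 gives a bounded unbiased estimator of $x_\nu$.

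**Cost of a step.** The only nontrivial query is whether a hardcore vertex is shown a $1$. For pins made outside the estimator, we keep at each vertex a counter of the $1$s shown to it. Making or removing such a pin costs $O(\Delta)$ if it shows a $1$, and $O(1)$ otherwise. For pins made inside the estimator, we test adjacency to each ancestor.

A step at depth $g$ thus costs $O(g+1)$. The experiment $\mathrm{Expand}$ descends only a constant number of levels. Starting from a child of the root, the total expected time is
$$\sum_{g\ge0}(1-\sigma/4)^g\,O(g+1)=O(1).$$

**Drawing a spin.** Let $\nu$ be a root. For its children, $r_i=r_i^{(L)}(1+\varepsilon w_ix_i)$ is now estimable. By (7), (11) and Lemma 10(d), so is $r_\nu$. Lemma 10(b) then gives a coin of bias $e^{-13}r_\nu$.

Propose spin $1$ with probability $\lambda_\nu/(1+\lambda_\nu)$, and spin $0$ otherwise. Accept $1$ with probability $e^{-13}r_\nu$ and $0$ with probability $e^{-13}$, repeating until acceptance. This draws the spin exactly, in any state, in constant expected time.

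Sampling and pinning the vertices of $U$ in turn gives $\mu_U$. In the hardcore model each spin is $1$ with probability at most $12/\Delta$, so the counters cost $O(1)$ per vertex in expectation. This proves the first assertion of Theorem 2.

### 4.4 Updates

We use the local sampler to implement a recursive coupling of the kind analysed in [CZ, CF].

The procedure $\mathrm{Flip}(v)$ is called when $v$ is pinned and shows $X_v$ to all its neighbours, and the free spins have the Gibbs law of the current state. It switches the spin shown to each neighbour in array order, and finally sets $X_v\leftarrow1-X_v$.

Consider the switch at a free neighbour $u$. Let $s$ be the spin of $u$ that the switch favours. Put $\kappa=1-e^{-4|\beta_{uv}|}$ for the Ising model and $\kappa=1$ for the hardcore model. With probability $\kappa$, the procedure *inspects* $u$:

> If $X_u\ne s$, draw a fresh spin from the marginal at $u$ in the new state. If it equals $s$, pin $u$, call $\mathrm{Flip}(u)$, and unpin $u$.

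**Correctness.** In the Ising model, let $O$ be the new odds of $s$ at $u$. The old odds are $(1-\kappa)O$. The probability that $u$ ends with the other spin is
$$\frac1{1+(1-\kappa)O}\Big(1-\kappa+\frac\kappa{1+O}\Big)=\frac1{1+O},$$
as required. In the hardcore model, either the old probability of $s$ is $0$ or its new probability is $1$. In both cases $u$ again ends with the correct marginal.

Given the spin at $u$, the switch does not affect the law of the other free spins. The decision to flip depends on $X$ only through $X_u$. So a recursive call receives a correctly distributed input. By induction on the number of free vertices, $X$ has the Gibbs law of the current state after every switch.

**Number of calls.** Spins move only towards $s$. So the neighbour in slot $i$ is flipped with probability equal to the change in its marginal. By (8), this is exactly $|a_i(r_i)|$. Here the child $i$ is defined as in Section 4.1, with $0$ and $1$ exchanged if $v$ is flipped from $1$ to $0$.

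Let $N_\nu$ be the expected total number of calls generated by a call at node $\nu$, including that call. Then $N_\nu=1+\sum_i|a_i(r_i)|N_i$. Induction, Lemma 9 and $w_\nu\ge1/3$ give
$$N_\nu\le3w_\nu(r_\nu)/\sigma$$
at non-root nodes. At a root, $N_\nu\le1+36w_*/\sigma$.

**Time per call.** For the Ising model, $\kappa\le4|\beta_{uv}|\le12/\Delta$. Preselect slots with probability $\min(1,12/\Delta)$ by geometric jumps, and thin them to obtain the inspected slots. Passing over the other slots only moves the boundary stored in the pin. So $\mathrm{Flip}$ takes expected time $O(1)$, including recursion. For the hardcore model we scan all slots and maintain the counters, so it takes expected time $O(\Delta)$.

**Processing an update.** Proceed as in the proof of Theorem 1(b). Draw $Y\sim\mu_U$ from the new model, pin $U$ at $X_U$, and flip each $v\in U$ with $X_v\ne Y_v$. Then unpin $U$. The output is exact.

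For the Ising model the expected time is $O(|U|)$. For the hardcore model, a vertex $v\in U$ incurs the $O(\Delta)$ cost only if $X_v=1$ or $Y_v=1$. This has probability at most $24/\Delta$. Given $(X_U,Y)$, each flip has a correctly distributed input. The expected time is again $O(|U|)$.

### 4.5 The lower bound at the threshold

Take the complete $d$-ary tree of height $H$.

For the hardcore model, give the leaves activity $1/(d-1)\le\lambda_c$ and all other vertices activity $\lambda_c$. By (7), every vertex is occupied with probability $1/d$ in its own subtree. Along a downward path, the spins form a two-state Markov chain with second eigenvalue $-1/d$.

For the Ising model, take zero field and $\tanh\beta=1/d$. The second eigenvalue is then $1/d$.

In either model, halve the activity of the root. This changes the root marginal by some $c>0$ independent of $H$, and leaves the transition probabilities unchanged. Each of the $d^k$ marginals at depth $k$ therefore changes by $cd^{-k}$. Every coupling of the old and new distributions has at least $c(H+1)=\Omega(\log n)$ expected disagreements, and a dynamic sampler must write each of them. This completes the proof of Theorem 2. ∎

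## 5. Proof of Corollary 3

**Colourings.** Condition (1) holds with $\gamma=(q-\Delta)/q$. In the first two regimes, coupling independence with a constant depending only on $q$ and $\Delta$ is proved in [CFGZZ], using the couplings of [CDMPP] and [CV]. In the large-girth regime it is due to [CLMM]; see also [CFGZZ, Section 1.1]. Theorem 1 applies.

**Matchings.** Matchings with activity $\lambda$ form a hardcore model on the line graph, with $\gamma=1/(1+\lambda)$. Isolated variables can be added or removed trivially, so inserting or deleting an edge is an update of bounded size.

We claim that the matching distributions of $G$ and $G-v$ have a coupling with at most $\lambda\Delta$ expected disagreements. This is the standard alternating-path coupling. The vertex $v$ is unmatched with probability at least $1/(1+\lambda\Delta)$, and then the matching has the law for $G-v$. If $v$ is matched to $u$, the remainder has the law for $G-v-u$. By induction on the number of vertices, the expected distance is at most
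$$\frac{\lambda\Delta}{1+\lambda\Delta}(1+\lambda\Delta)=\lambda\Delta.$$
Changing a pinned edge from absent to present deletes at most two vertices from the graph of free edges. So Theorem 1 applies with $C=1+2\lambda\Delta$.

**Counting.** We use [CCLZ, Theorem 1.4], which states the following. Suppose the hardcore model with $\lambda\le(1-4\delta)\lambda_c(\Delta)$ has a perfect marginal sampler with $O(1)$ expected time on graphs of maximum degree $\Delta$. Then its partition function has an FPRAS with expected time $\widetilde O(n^{2-c}\varepsilon^{-2(1-c)})$, where
$$c=\log\tfrac1{1-\delta}\Big/\log\tfrac\Delta{1-\delta}.$$
The procedure $\mathrm{Flip}$ shows that these models are coupling independent. So Theorem 1(a) supplies the required sampler. It works under arbitrary pinnings, needs no preprocessing, and accesses the instance only through local queries. ∎
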